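\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\BS}{BS}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cited}[lemma]{Theorem}
\numberwithin{equation}{section}

\title{Infinitely presented abelian-by-cyclic groups up to quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farb and Mosher classified the finitely presented, non-polycyclic abelian-by-cyclic groups up to quasi-isometry. We extend the classification to all finitely generated, non-polycyclic abelian-by-cyclic groups of finite torsion-free rank, and we describe every finitely generated group quasi-isometric to one of them. For instance, a group is quasi-isometric to $\Z[1/6]\rtimes_{3/2}\Z$ only if it is commensurable with it.
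\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large scale geometry of some of the simplest solvable groups without a finite presentation. For coprime $m,n\geq 1$ with $mn>1$, let
$$\Gamma(m,n)=\Z[1/mn]\rtimes_{n/m}\Z .$$
When $m=1$ this is the Baumslag-Solitar group $\BS(1,n)$. Farb and Mosher proved its quasi-isometric rigidity \cite{FM98,FM99}, and then treated all finitely presented, non-polycyclic abelian-by-cyclic groups \cite{FM00}. When $m,n\geq 2$, the group $\Gamma(m,n)$ is not finitely presented, and their coarse topology does not apply to it. To our knowledge, the problems of classification and rigidity were open even for $\Gamma(2,3)$. We solve both for a much larger class.

Let $\Gamma=G_0\rtimes\langle t\rangle$ be finitely generated, with $t$ of infinite order and $G_0$ abelian of finite torsion-free rank $k$. We call $\Gamma$ an \emph{abelian-by-cyclic group of finite torsion-free rank}. The rank condition says exactly that $\Gamma$ does not contain $\Z\wr\Z$. Choose a finitely generated subgroup $L\subset G_0$ whose translates $t^jL$ generate $G_0$, and set
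$$B^+=\sum_{j\geq 0}t^jL,\qquad B^-=\sum_{j\leq 0}t^jL,\qquad n=[B^+:tB^+],\qquad m=[B^-:t\inv B^-].$$
Let $M\in\GL_k(\Q)$ be the action of $t$ on $G_0\otimes\Q$. We call $(M,m,n)$ the \emph{type} of $\Gamma$. The indices $m,n$ are finite and independent of $L$, and $\Gamma$ is polycyclic exactly when $m=n=1$ (Proposition \ref{prop:abc}).

The torsion-free examples are the groups $\Gamma_M=\big(\sum_{j\in\Z}M^j\Z^k\big)\rtimes_M\Z$ for $M\in\GL_k(\Q)$. Scale the characteristic polynomial of $M$ to a primitive integer polynomial, and let $m_M$ and $n_M$ be the absolute values of its leading and constant coefficients. Then $\Gamma_M$ has type $(M,m_M,n_M)$.

The \emph{absolute Jordan form} of a matrix is its complex Jordan form with each eigenvalue replaced by its modulus, up to the order of the blocks. Two types $(M,m,n)$ and $(N,m',n')$ are \emph{equivalent} if, after possibly replacing the second by $(N\inv,n',m')$, there are integers $r,s\geq 1$ such that
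$$m^r=(m')^s,\qquad n^r=(n')^s,\qquad M^r\text{ and }N^s\text{ have the same absolute Jordan form.}$$

\begin{theorem}[\textbf{Classification}]\label{thm:class}
Let $\Gamma$ and $\Gamma'$ be abelian-by-cyclic groups of finite torsion-free rank, with $\Gamma$ not polycyclic. They are quasi-isometric if and only if their types are equivalent.
\end{theorem}

\subsection*{Groups quasi-isometric to $\Gamma$.}
A \emph{horocyclic structure} on a group $G$ is a decomposition $G=G_0\rtimes\langle t\rangle$, with $t$ of infinite order, together with subgroups $B^+,B^-\subset G_0$ satisfying the following conditions.
\begin{itemize}
\item[(H1)] The torsion elements of $G_0$ form a subgroup $W$, and $A=G_0/W$ is abelian.
\item[(H2)] We have $tB^+t\inv\subset B^+$ with finite index $n$, and $t\inv B^-t\subset B^-$ with finite index $m$. Moreover $G_0=\bigcup_{j\geq0}t^{-j}B^+t^j=\bigcup_{j\geq0}t^jB^-t^{-j}$.
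\item[(H3)] The group $P=B^+\cap B^-$ is finitely generated and virtually abelian.
\item[(H4)] $G_0=B^+B^-$.
\end{itemize}
Its type is $(M,m,n)$, where $M$ is the action of $t$ on $A\otimes\Q$. When $P$ is finite, such groups are cross-wired lamplighters in the sense of Cornulier, Fisher and Kashyap \cite{CFK}, on whose conditions ours are modelled.

\begin{theorem}[\textbf{Structure theorem}]\label{thm:structure}
Let $\Gamma$ be as in Theorem \ref{thm:class}. A finitely generated group $\Lambda$ is quasi-isometric to $\Gamma$ if and only if some finite index subgroup of $\Lambda$ has a horocyclic structure whose type is equivalent to that of $\Gamma$. In particular, $\Lambda$ is then virtually an extension of some $\Gamma_N$ by a locally finite normal subgroup.
\end{theorem}

\subsection*{Formula for the branching numbers.}
We control the locally finite subgroup with an idea from Caplinger's study of lattices acting on the model space of $\BS(1,n)$ \cite{Cap}. He measures a vertex stabilizer by its translation length and by the order of its finite kernel. Conjugation by a hyperbolic element rescales the translation length, and this has to be balanced by motion in the tree. The indices involved are integers, so the balance eventually becomes exact. We apply this to stabilizers of pairs of vertices in two trees. The result (Lemma \ref{lem:balance}) is that every horocyclic structure satisfies
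$$m=w\cdot m_M,\qquad n=w\cdot n_M$$
for an integer $w\geq1$, and that $W$ is finite exactly when $w=1$. In Caplinger's setting $m=1$, which forces $w=1$.

\subsection*{Rigidity.}
Call $\Gamma$ \emph{rigid} if every finitely generated group quasi-isometric to it has a finite index subgroup isomorphic to some $\Gamma_N$.

\begin{theorem}[\textbf{Rigidity}]\label{thm:rigid}
Let $\Gamma$ be as in Theorem \ref{thm:class}, of type $(M,m,n)$.
\begin{enumerate}
\item $\Gamma$ is rigid if and only if its type is not equivalent to $(N,wm_N,wn_N)$ for any $N\in\GL_k(\Q)$ and any integer $w\geq2$.
\item If $\gcd(m,n)=1$, then $\Gamma$ is rigid.
\item If $\Gamma=\Gamma_M$ and all eigenvalues of $M$ are real, then $\Gamma$ is rigid.
\end{enumerate}
\end{theorem}

Some hypothesis is needed. If $M=\frac15\left(\begin{smallmatrix}3&-4\\4&3\end{smallmatrix}\right)$, then $\Gamma_M$ has type $(M,5,5)$, so it is quasi-isometric to $\Z^2\times(\Z/5\wr\Z)$.

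\begin{corollary}[\textbf{Rank one}]\label{cor:rankone}
Let $m,n\geq1$ be coprime with $mn>1$. A finitely generated group is quasi-isometric to $\Gamma(m,n)$ if and only if it is abstractly commensurable with $\Gamma(m,n)$. Two such groups $\Gamma(m,n)$ and $\Gamma(m',n')$ are quasi-isometric if and only if $(n/m)^r=(n'/m')^s$ for some nonzero integers $r,s$.
\end{corollary}

This contrasts with the groups $\BS(m,n)$ for $1<m<n$, which are all quasi-isometric to each other \cite{Wh01}, although $\Gamma(m,n)$ is the largest metabelian quotient of $\BS(m,n)$ when $m,n$ are coprime. We do not classify polycyclic groups, or abelian-by-cyclic groups containing $\Z\wr\Z$.

\subsection*{Overview.}
Section \ref{sec:prev} discusses earlier work and states the results we quote. Section \ref{sec:space} constructs a model space for each type. Section \ref{sec:groups} shows that a group with a horocyclic structure acts on its model space, and proves the formula for the branching numbers. The main geometric step is in Section \ref{sec:fibers}, where we show that quasi-isometries preserve the Euclidean fibers of these spaces. Theorems \ref{thm:class}, \ref{thm:structure} and \ref{thm:rigid} are proved in Sections \ref{sec:class}, \ref{sec:structure} and \ref{sec:rigid}.

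\section{Previous work}\label{sec:prev}

\subsection*{The finitely presented case.}
By Bieri and Strebel \cite{BS}, $\Gamma$ is finitely presented exactly when $m=1$ or $n=1$. In that case Theorem \ref{thm:class} and rigidity are essentially the main results of \cite{FM00}, and they are the starting point for the program described in \cite{FMp}. Farb and Mosher locate fibers by intersecting coarsely embedded hyperplanes in a bundle over a tree. Section \ref{sec:fibers} adapts their argument. We quote one of their theorems.

\begin{cited}[Farb-Mosher \cite{FM98}]\label{thm:FM}
Let $n,n'\geq2$. If $\BS(1,n)$ and $\BS(1,n')$ are quasi-isometric, then $n^r=(n')^s$ for some integers $r,s\geq1$.
\end{cited}

\subsection*{Lamplighter groups.}
The case $k=0$ is due to Eskin, Fisher and Whyte \cite{EFW}, together with \cite{CFK}. Let $Y(m,n)$ be the Diestel-Leader graph (see Section \ref{sec:space}).

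\begin{cited}[Eskin-Fisher-Whyte \cite{EFW}]\label{thm:EFW}
Let $m,m'\geq2$.
\begin{enumerate}
\item If $Y(m,m)$ and $Y(m',m')$ are quasi-isometric, then $m$ and $m'$ are powers of a common integer.
\item A quasi-isometry of $Y(m,m)$ sends each level set of the height function to within bounded distance of a level set. The bound depends only on $m$ and the quasi-isometry constants.
\end{enumerate}
\end{cited}

We need this theorem only when the powers of $M$ are bounded. In particular, Corollary \ref{cor:rankone} does not depend on coarse differentiation. Genevois and Tessera \cite{GT} study lamplighters over one-ended groups by lifting coarse embeddings to finitely presented covers. We borrow this strategy in Section \ref{sec:fibers}.

\subsection*{Quasi-actions on trees.}
We use the following theorem to pass from quasi-actions to actions.

\begin{cited}[Mosher-Sageev-Whyte \cite{MSW}]\label{thm:MSW}
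A cobounded quasi-action of a group on a regular tree of finite valence at least $3$ is quasi-conjugate to an isometric action on a tree of bounded valence.
\end{cited}

\subsection*{Lattices and envelopes.}
Dymarz \cite{Dy} determined the locally compact groups in which $\BS(1,n)$ or a lamplighter group is a uniform lattice. Caplinger \cite{Cap} classified the lattices in the isometry group of the model space of $\BS(1,n)$. He identifies them by quoting quasi-isometric rigidity. We argue in the opposite direction, and deduce rigidity from an analysis of stabilizers like his. Le Boudec \cite{LB} showed that a solvable group of finite rank can share a cocompact envelope with a group that is not virtually solvable. The example after Theorem \ref{thm:rigid} is flexibility of the same kind, and we do not claim it as new. On the polycyclic side, a recent preprint \cite{OAI} proves that the class of virtually polycyclic groups is closed under quasi-isometry. We do not use it.

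\section{The space $X(M,m,n)$}\label{sec:space}

From now on, a \emph{type} is any triple $(M,m,n)$ with $M\in\GL_k(\R)$, $k\geq0$, integers $m,n\geq1$, and $|\det M|=n/m$. A \emph{coarse embedding} is a map $\phi$ with $\rho_-(d(p,p'))\leq d(\phi p,\phi p')\leq\rho_+(d(p,p'))$ for some functions $\rho_\pm$ tending to infinity. It is a \emph{coarse equivalence} if it is also coarsely onto. A coarse equivalence between geodesic spaces is a quasi-isometry, with controlled constants. We write $\nb_a$ for a closed $a$-neighborhood, and $\asymp$ for equality up to a bounded multiplicative error.

\subsection*{Diestel-Leader graphs.}
Let $T_n$ be the tree with a height function $h$ in which every vertex has one parent, one unit lower, and $n$ children, one unit higher. The graph $Y(m,n)$ has vertices
$$\{(x,x')\in T_n\times T_m: h(x)+h(x')=0\},$$
and two vertices are adjacent when both coordinates are. Set $h(x,x')=h(x)$. A path is \emph{vertical} if $h$ is strictly monotone along it. The top of a vertical segment determines all its first coordinates, and the bottom determines all its second coordinates. So two vertices are joined by at most one vertical segment.

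Suppose $h(x)\leq h(z)$. To go from $(x,x')$ to $(z,z')$, descend until the first coordinate is a common ancestor of $x$ and $z$, climb until the second is a common ancestor of $x'$ and $z'$, and descend again. This gives
\begin{equation}\label{eq:DL}
\max\{d(x,z),d(x',z')\}\leq d\big((x,x'),(z,z')\big)\leq d(x,z)+d(x',z').
\end{equation}
If $x=z$, this path never goes below its starting height. If $x'=z'$, it never goes above it.

\subsection*{Construction of $X(M,m,n)$.}
For $j\in\Z$ and $v\in\R^k$, set $|v|_j=|M^{-j}v|$, and interpolate these norms linearly for real $j$. Let $Z$ be a connected, locally finite graph with a height function that changes by $\pm1$ along edges. Let $X_M(Z)$ be $\R^k\times Z$, where a path $(v,z)$ has length $\int(|\dot v|_{h(z)}+|\dot z|)$. This is a proper geodesic space. We define
$$X(M,m,n)=X_M(Y(m,n)).$$
The sets $F_z=\R^k\times\{z\}$ are called \emph{fibers}. Every point of $F_z$ is at distance exactly $d(z,z')$ from $F_{z'}$.

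Norms at nearby heights are uniformly comparable. So for each $r$ there is a constant $C_r$, depending only on $M$ and $r$, such that any points $p=(v,z)$ and $p'=(v',z')$ satisfy
\begin{equation}\label{eq:basic}
d(z,z')\leq d(p,p')\leq d(z,z')+|v-v'|_{h(z)},\qquad d(p,p')\leq r\ \Longrightarrow\ |v-v'|_{h(z)}\leq C_r.
\end{equation}
The next lemma follows at once.

\begin{lemma}\label{lem:product}
Let $\alpha:Z\to Z'$ be a quasi-isometry of vertex sets, and let $L\in\GL_k(\R)$ satisfy $|N^{-h(\alpha z)}Lv|\asymp|M^{-h(z)}v|$ uniformly in $v$ and $z$. Then $(v,z)\mapsto(Lv,\alpha z)$ defines a quasi-isometry $X_M(Z)\to X_N(Z')$.
\end{lemma}

\begin{lemma}\label{lem:if}
Equivalent types have quasi-isometric model spaces.
\end{lemma}

\begin{proof}
Exchanging the two trees gives an isometry $X(M,m,n)\cong X(M\inv,n,m)$. The vertices of $Y(m,n)$ with height in $r\Z$ are the vertices of $Y(m^r,n^r)$, with heights multiplied by $r$. By \eqref{eq:DL} and Lemma \ref{lem:product}, $X(M^r,m^r,n^r)$ is quasi-isometric to $X(M,m,n)$.

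Finally, the real Jordan decomposition gives $M=EJ$, where $E$ and $J$ commute, the powers of $E$ are bounded, and the Jordan form of $J$ is the absolute Jordan form of $M$. Then $|M^{-j}v|\asymp|J^{-j}v|$. Real matrices with the same Jordan form are conjugate over $\R$, so Lemma \ref{lem:product} finishes the proof.
\end{proof}

\subsection*{Collapsing short loops.}
When $m,n\geq2$, the graph $Y(m,n)$ has essential loops at every scale. The following maps remove those of any given scale.

\begin{lemma}\label{lem:collapse}
For each integer $R\geq1$ there is a surjective, height-preserving quasi-isometry $q_R$ of the vertex set of $Y(m,n)$ that sends every ball of radius $R$ into a vertical line.
\end{lemma}

\begin{proof}
In each tree, send a vertex to its $R$th ancestor, and then apply a fixed automorphism raising heights by $R$. This is a surjective, height-preserving quasi-isometry of the tree. Let $q_R$ be the product of the two maps, which is a quasi-isometry by \eqref{eq:DL}. If $d(x,x_0)\leq R$ in a tree, then the $R$th ancestor of $x$ lies on the downward ray from $x_0$. So each coordinate of the image of an $R$-ball lies on a fixed vertical line.
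\end{proof}

By Lemma \ref{lem:product}, $(v,y)\mapsto(v,q_Ry)$ is a quasi-isometry of $X(M,m,n)$, which we also call $q_R$.

\section{Groups with a horocyclic structure}\label{sec:groups}

Fix a horocyclic structure of type $(M,m,n)$ on $G$. Set
$$B_i^+=t^{-i}B^+t^i,\qquad B_j^-=t^jB^-t^{-j},\qquad P_{i,j}=B_i^+\cap B_j^-.$$
Then $tP_{i,j}t\inv=P_{i-1,j+1}$. For $i,j\geq0$, the groups $P_{i,j}$ contain $P$ with finite index, and their union is $G_0$. So each of them meets $W$ in a finite group, and projects to a lattice in $A\otimes\R\cong\R^k$, where $k$ is the rank of $P$. In particular, $W$ is locally finite.

\subsection*{The branching numbers.}
We first recall a form of Yuzvinskii's entropy formula.

\begin{lemma}\label{lem:growth}
Let $M\in\GL_k(\Q)$ and let $L\subset\Q^k$ be a lattice. Then $[L+ML+\dots+M^sL:L]\asymp m_M^s$ as $s\to\infty$.
\end{lemma}

\begin{proof}
The index is a product of local indices. Only the primes dividing a denominator of $M$, written in a basis of $L$, contribute. For such a prime $p$, split $\Q_p^k=V\oplus V'$ into $M$-invariant subspaces, where the eigenvalues satisfy $|\lambda|_p\leq1$ on $V$ and $|\lambda|_p>1$ on $V'$. Choose $\Z_p$-lattices $U\subset V$ and $U'\subset V'$ with $MU\subset U$ and $MU'\supset U'$.

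For some $e$, the lattice $L\otimes\Z_p$ lies between $p^{e}(U\oplus U')$ and $p^{-e}(U\oplus U')$. The sum of its first $s+1$ translates then lies between $p^{e}(U\oplus M^sU')$ and $p^{-e}(U\oplus M^sU')$. So the local index is comparable to $\prod_\lambda\max(1,|\lambda|_p)^s$. By Gauss's lemma,
\begin{equation}\label{eq:gauss}
m_M=\prod_p\prod_\lambda\max(1,|\lambda|_p),
\end{equation}
where $\lambda$ runs over the eigenvalues of $M$ with multiplicity.
\end{proof}

The next lemma is our counterpart of \cite[Lemmas 4.1 and 4.3]{Cap}. The lattices $L_s$ replace Caplinger's translation lengths, and the groups $W_s$ replace his finite kernels.

\begin{lemma}\label{lem:balance}
There is an integer $w\geq1$ with $m=w\,m_M$ and $n=w\,n_M$. The group $W$ is finite if and only if $w=1$.
\end{lemma}

\begin{proof}
Let $i+j\geq0$. Conjugating (H4) and taking inverses gives $G_0=B_i^+B_j^-=B_j^-B_i^+$. Hence
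$$B_{i+1}^+=P_{i+1,j}B_i^+,\qquad B_{j+1}^-=P_{i,j+1}B_j^-.$$
These equalities give the first two formulas below. Intersecting the first equality with $B^-_{j+1}$ gives the third:
\begin{equation}\label{eq:indices}
[P_{i+1,j}:P_{i,j}]=n,\qquad[P_{i,j+1}:P_{i,j}]=m,\qquad P_{i+1,j+1}=P_{i+1,j}P_{i,j+1}.
\end{equation}

For $s\geq0$, let $L_s$ be the image of $P_{0,s}$ in $A$. Let $W_s=W\cap P_{0,s}$ and $w_s=[W_{s+1}:W_s]$. Since $P_{i,j}=t^{-i}P_{0,i+j}t^i$, the image of $P_{i,j}$ in $A$ is $M^{-i}L_{i+j}$, and $|W\cap P_{i,j}|=|W_{i+j}|$. So \eqref{eq:indices} gives
\begin{equation}\label{eq:balance}
m=w_s\,[L_{s+1}:L_s],\qquad n=w_s\,[L_{s+1}:ML_s],\qquad L_{s+2}=L_{s+1}+ML_{s+1}.
\end{equation}
In particular $n/m=|\det M|=n_M/m_M$.

Since $P_{1,s}\cap P_{0,s+1}=P_{0,s}$, the coset space $(W\cap P_{1,s})/W_s$ injects into $(W\cap P_{1,s+1})/W_{s+1}$. These sets have $w_s$ and $w_{s+1}$ elements. So $(w_s)$ is a nondecreasing sequence of integers bounded by $m$, and it is eventually equal to some $w$.

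By \eqref{eq:balance}, we have $[L_{s+1}:L_1]\asymp(m/w)^s$ and $L_{s+1}=L_1+ML_1+\dots+M^sL_1$. Lemma \ref{lem:growth} now gives $m=w\,m_M$, and hence $n=w\,n_M$. Finally, $W$ is the increasing union of the groups $W\cap P_{j,j}$, which have order $|W_{2j}|$. So $W$ is finite exactly when $w=1$.
\end{proof}

\subsection*{The action on $X(M,m,n)$.}

\begin{proposition}\label{prop:action}
The group $G$ acts properly and cocompactly by isometries on $X(M,m,n)$. In particular, $G$ is finitely generated and quasi-isometric to this space.
\end{proposition}

\begin{proof}
Let $\chi:G\to\Z$ be the homomorphism with kernel $G_0$ and $\chi(t)=1$. Give $gB^+\in G/B^+$ the height $\chi(g)$ and the parent $gt\inv B^+$. Give $gB^-\in G/B^-$ the height $-\chi(g)$ and the parent $gtB^-$. By (H2), this defines actions of $G$ on $T_n$ and $T_m$, and hence on $Y(m,n)$. By (H4), the last action is transitive on vertices. The vertex $(B^+,B^-)$ has stabilizer $P$.

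The quotient $G/W=A\rtimes_M\Z$ acts on $\R^k$, with $A$ acting by translations and $t$ by $M$. Since $|Mv|_{j+1}=|v|_j$, the diagonal action on $X(M,m,n)$ is isometric. The group $P$ acts on its fiber with finite kernel, through a lattice of translations. So the action of $G$ is proper and cocompact.
\end{proof}

\begin{proposition}\label{prop:abc}
Let $\Gamma=G_0\rtimes\langle t\rangle$ be an abelian-by-cyclic group of finite torsion-free rank. The subgroups $B^\pm$ of the introduction define a horocyclic structure on $\Gamma$. The indices $m,n$ do not depend on $L$, and $m=n=1$ if and only if $\Gamma$ is polycyclic.
\end{proposition}

\begin{proof}
Conditions (H1) and (H4) are clear, as are the unions in (H2). The $\Z[t^{\pm1}]$-module $G_0$ is finitely generated and has finite torsion-free rank. So it is killed by an integer polynomial with nonzero constant term. That constant term kills $B^+/tB^+$, which is a quotient of $L$ and is therefore finite. Symmetrically, $B^-/t\inv B^-$ is finite.

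For (H3), use generators of $L$ to write $G_0=\Z[t^{\pm1}]^e/K$. The submodule $K$ is generated by finitely many elements supported in degrees $[0,d]$, for some $d$. Suppose that $b^+\in\Z[t]^e$ and $b^-\in\Z[t\inv]^e$ have the same image in $G_0$. Then $b^+-b^-=r^++r^-$, where $r^+\in K$ is supported in degrees $\geq0$ and $r^-\in K$ is supported in degrees $\leq d$. The element $b^+-r^+=b^-+r^-$ is supported in $[0,d]$. So $B^+\cap B^-$ lies in the finitely generated group $L+tL+\dots+t^dL$.

Two choices of $L$ give commensurable groups $B^+$, since each lies in a translate of the other. So they give the same $n$, and likewise the same $m$. If $m=n=1$, then $G_0=B^+\cap B^-$ is finitely generated. Conversely, if $G_0$ is finitely generated, then both unions in (H2) terminate, and $m=n=1$.
\end{proof}

Together with Lemma \ref{lem:balance}, this shows that $\Gamma_M$ has type $(M,m_M,n_M)$.

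\section{Quasi-isometries preserve fibers}\label{sec:fibers}

Throughout this section and the next, let
$$f:X=X(M,m,n)\to X'=X(N,m',n')$$
be a quasi-isometry, with $mn>1$. Write $Y$ and $Y'$ for the base graphs, and $k$ and $k'$ for the dimensions of the fibers. A constant is \emph{uniform} if it depends only on the two types and on the constants of $f$. After a bounded change, we may assume that $f$ takes values in fibers over vertices.

\begin{proposition}\label{prop:fibers}
We have $k=k'$ and $m'n'>1$. There is a quasi-isometry $\bar f:Y\to Y'$ with uniform constants such that, for every vertex $y$, the sets $f(F_y)$ and $F_{\bar fy}$ are at uniformly bounded Hausdorff distance.
\end{proposition}

The proof has three steps.
\begin{enumerate}
\item Restrict $f$ to the part of $X$ over a subtree of $Y$, and lift it to the universal cover of $X'$.
\item Show that the lift is injective on top-dimensional homology.
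\item Apply this to a tripod, and find a fiber where the three images meet.
\end{enumerate}

\subsection*{Step 1: lift to a bundle over a tree.}

\begin{lemma}\label{lem:approx}
Let $E$ be a proper metric space and let $Z$ be a locally finite tree with a height function. Every coarse embedding $\phi:E\to X_N(Z)$ is at bounded distance from a continuous map, with a bound depending only on $N$ and $\rho_+$. Two continuous coarse embeddings $E\to X_N(Z)$ at finite distance are properly homotopic.
\end{lemma}

\begin{proof}
Choose a maximal $1$-separated set $\{e_i\}\subset E$ and a partition of unity $\{\beta_i\}$ subordinate to the open balls $B(e_i,2)$. Write $\phi(e_i)=(v_i,z_i)$. Send $e\in E$ to
\begin{equation}\label{eq:average}
\Big(\sum_i\beta_i(e)v_i,\ \text{the barycenter of }\sum_i\beta_i(e)\delta_{z_i}\Big).
\end{equation}
Barycenters in a tree vary continuously with the weights, and balls in trees and in normed spaces are convex. So this map is continuous, and it is close to $\phi$ by \eqref{eq:basic}. For the second claim, move along straight lines in the first coordinate and along geodesics in $Z$. By \eqref{eq:basic}, the tracks of this homotopy have bounded length.
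\end{proof}

Let $\widetilde Y'$ be the universal covering tree of $Y'$, with the lifted height function. Then $\widetilde X'=X_N(\widetilde Y')$ is the universal cover of $X'$.

\begin{lemma}\label{lem:lift}
Let $Z\subset Y$ be an isometrically embedded subtree, and let $S=X_M(Z)$. There are a uniform $R$ and a continuous coarse embedding $\phi:S\to\widetilde X'$, with uniform control, whose projection to $X'$ is uniformly close to $q_R\circ f|_S$.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, the inclusion $S\to X$ is a coarse embedding with uniform control. Choose $R$ so that $f$ sends each ball of radius $3$ in $S$ to a set lying over a ball of radius $R$ in $Y'$. By Lemma \ref{lem:collapse}, $q_Rf$ sends each such ball to a set lying over a vertical line.

Apply formula \eqref{eq:average} to $q_Rf|_S$, taking the barycenter inside a vertical line that contains the relevant points $z_i$. The result does not depend on the line, because vertical segments are determined by their endpoints. We obtain a continuous map $\phi_0:S\to X'$ that is uniformly close to $q_Rf|_S$. It sends each unit ball to a uniformly bounded set lying over a vertical line.

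The space $S$ is contractible, so $\phi_0$ lifts to a map $\phi:S\to\widetilde X'$. A unit ball of $S$ is connected, so its image under $\phi$ lies over a single lift of a vertical line. By \eqref{eq:basic}, this image is uniformly bounded. Since $S$ is geodesic, this gives a uniform upper control for $\phi$. The lower control holds because $\widetilde X'\to X'$ is $1$-Lipschitz.
\end{proof}

\subsection*{Step 2: top-dimensional homology.}
We write $H_*$ for Borel-Moore homology with $\Z/2$ coefficients, that is, the dual of compactly supported \v Cech cohomology. It is functorial for proper maps and invariant under proper homotopy. It vanishes above the dimension of the space.

For a locally finite graph $Z$, the group $H_{k+1}(\R^k\times Z)\cong H_1(Z)$ consists of the \emph{even} sets of edges, meaning those that meet every vertex an even number of times. We use two consequences of the long exact sequence of a closed subset $C\subset\R^k\times Z$.
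\begin{itemize}
\item[(a)] The map $H_{k+1}(C)\to H_{k+1}(\R^k\times Z)$ is injective, since $H_{k+2}$ of the complement of $C$ vanishes.
\item[(b)] If an even set $\mathcal E$ comes from $H_{k+1}(C)$, then $\R^k\times\mathcal E\subset C$. Indeed, the class restricts to zero on the complement of $C$.
\end{itemize}

Let $\phi$ be as in Lemma \ref{lem:lift}. It is proper, so its image is closed. Applying Lemma \ref{lem:approx} to a coarse inverse gives a continuous coarse embedding
$$\psi:\phi(S)\to S$$
such that $\psi\phi$ and $\phi\psi$ are at finite distance from the identity. Then $\psi\phi$ is properly homotopic to the identity, so $H_{k+1}(S)\to H_{k+1}(\phi(S))$ is injective.

Take $Z$ to be a vertical line. Then $H_{k+1}(S)\neq0$, so $k\leq k'$. The same argument for a quasi-inverse of $f$ gives $k=k'$. By (a), we conclude that for every $Z$ the map
\begin{equation}\label{eq:inj}
\phi_*:H_{k+1}(S)\to H_{k+1}(\widetilde X')\quad\text{is injective.}
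\end{equation}

\subsection*{Step 3: tripods.}

\begin{lemma}\label{lem:tripod}
We have $m'n'>1$. For every vertex $y\in Y$, a uniform neighborhood of $f(F_y)$ contains a fiber of $X'$ over a vertex.
\end{lemma}

\begin{proof}
By symmetry, assume $n\geq2$. Choose a downward vertical ray $\ell_0$ from $y$, and two upward vertical rays $\ell_1,\ell_2$ whose first coordinates pass through different children. The tripod $Z=\ell_0\cup\ell_1\cup\ell_2$ projects isometrically to $T_n$, so it is isometrically embedded in $Y$. Let $S$, $\phi$ and $\psi$ be as above. Set $S_i=\R^k\times\ell_i$ and $S_{ij}=S_i\cup S_j$.

The classes $\mathcal E_{ij}=\phi_*[S_{ij}]$ are even sets of edges in $\widetilde Y'$. They are nonempty by \eqref{eq:inj}, and
$$\mathcal E_{01}+\mathcal E_{02}+\mathcal E_{12}=0.$$
A line has only one nonempty even set, so $Y'$ is not a line. This proves $m'n'>1$.

Every edge lies in none or exactly two of the sets $\mathcal E_{ij}$. For $\{i,j,l\}=\{0,1,2\}$, put $\mathcal E_i=\mathcal E_{ij}\cap\mathcal E_{il}$. These three sets are disjoint, and $\mathcal E_{ij}=\mathcal E_i\sqcup\mathcal E_j$. There is a uniform $a$ such that $\phi(p)=\phi(p')$ implies $d(p,p')\leq a$. By (b),
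\begin{equation}\label{eq:colors}
\R^k\times\mathcal E_i\subset\phi(S_{ij})\cap\phi(S_{il})\subset\phi(\nb_a(S_i)).
\end{equation}

We claim that some vertex of $\widetilde Y'$ meets two different sets $\mathcal E_i$. If not, then each $\mathcal E_i$ is itself even, and one of them is nonempty. The closed set $C=\R^k\times\mathcal E_i$ then carries a class $c$ whose image in $H_{k+1}(\widetilde X')$ is nonzero. By \eqref{eq:colors}, $\psi(C)\subset\nb_b(S_i)$ for some integer $b$. This neighborhood is the product of $\R^k$ with a one-ended tree, so its top homology vanishes. Hence $\phi_*\psi_*c=0$. But $\phi\psi|_C$ is properly homotopic to the inclusion of $C$, by Lemma \ref{lem:approx}. This contradiction proves the claim.

Let $\tilde z$ be a vertex meeting $\mathcal E_i$ and $\mathcal E_j$, with $i\neq j$. By \eqref{eq:colors}, every point of $F_{\tilde z}$ is the image of a point within $a$ of $S_i$ and within $2a$ of $S_j$. Such a point is within $2a$ of $F_y$. Projecting to $X'$, we see that a uniform neighborhood of $q_Rf(F_y)$ contains a fiber $F_z$. Choose $z_0$ with $q_Rz_0=z$. The quasi-isometry $q_R$ maps $F_{z_0}$ onto $F_z$, so a uniform neighborhood of $f(F_y)$ contains $F_{z_0}$.
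\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibers}]
Given $y$, let $\bar fy$ be a vertex whose fiber lies uniformly near $f(F_y)$. Since $m'n'>1$, Lemma \ref{lem:tripod} also applies to a quasi-inverse $g$ of $f$. So some fiber $F_{y'}$ lies uniformly near $g(F_{\bar fy})$, and hence uniformly near $F_y$.

Then $d(y,y')$ is uniformly bounded, so $F_y$ lies uniformly near $F_{y'}$ and hence near $g(F_{\bar fy})$. Applying $f$, we find that $f(F_y)$ lies uniformly near $F_{\bar fy}$. Finally, the Hausdorff distance between two fibers is the distance between their base points, so $\bar f$ is a quasi-isometry with uniform constants.
\end{proof}

\section{Classification up to quasi-isometry}\label{sec:class}

We keep the notation of Section \ref{sec:fibers}, and recover the type from $f$ in four steps.

\subsection*{Step 1: linearize $f$ on the fibers.}
Compare the use of differentiation in \cite{Wh10}.

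\begin{lemma}\label{lem:linear}
There are $L\in\GL_k(\R)$ and a uniform $K$ such that, for all $v\in\R^k$ and all vertices $y\in Y$,
\begin{equation}\label{eq:linear}
K\inv|M^{-h(y)}v|\leq|N^{-h(\bar fy)}Lv|\leq K|M^{-h(y)}v|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f_y(v)$ be the first coordinate of $f(v,y)$. Give the source of $f_y$ the norm of $F_y$, and its target the norm of $F_{\bar fy}$. By Proposition \ref{prop:fibers} and \eqref{eq:basic}, $f_y$ is a coarse equivalence with uniform control. So it is a $(K,C)$-quasi-isometry for uniform $K$ and $C$.

Fix a vertex $y_0$. By Arzel\`a-Ascoli, the maps $v\mapsto f_{y_0}(\tau v)/\tau$ converge to a map $f_\infty$ along some sequence $\tau\to\infty$. For each $y$, the difference $f_y-f_{y_0}$ is bounded, since $d((v,y),(v,y_0))$ does not depend on $v$. So the rescalings of $f_y$ have the same limit. Thus $f_\infty$ is $K$-bilipschitz for the pair of norms attached to every $y$. By Rademacher's theorem, it is differentiable at some point. Take $L$ to be its derivative there.
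\end{proof}

\subsection*{Step 2: $\bar f$ preserves levels.}
We show that there is a function $\theta:\Z\to\Z$ such that $|h(\bar fy)-\theta(h(y))|$ is uniformly bounded.

Suppose first that $\{N^j\}_{j\in\Z}$ is unbounded. Let $h(y_1)=h(y_2)$, and put $j=h(\bar fy_1)-h(\bar fy_2)$. By \eqref{eq:linear}, the matrix $N^j$ is $K^2$-bilipschitz. The Jordan form of $N$ shows that only finitely many of its powers have this property. So $|j|$ is uniformly bounded.

Now suppose that the powers of $N$ are bounded. By \eqref{eq:linear}, so are the powers of $M$. Both determinants then have modulus $1$, so $m=n\geq2$ and $m'=n'\geq2$. By Theorem \ref{thm:EFW}(1) and the proof of Lemma \ref{lem:if}, there is a quasi-isometry $Y'\to Y$ that rescales heights, up to bounded error. Compose it with $\bar f$ and apply Theorem \ref{thm:EFW}(2).

The same argument applies to a quasi-inverse of $\bar f$. Hence $\theta$ is a quasi-isometry of $\Z$ with uniform constants. After possibly replacing $(N,m',n')$ by $(N\inv,n',m')$, we may assume that $\theta$ is coarsely increasing.

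\subsection*{Step 3: $\bar f$ is a product of maps of trees.}

\begin{lemma}\label{lem:trees}
There are quasi-isometries $f^+:T_n\to T_{n'}$ and $f^-:T_m\to T_{m'}$, with uniform constants, such that the coordinates of $\bar f(x,x')$ are uniformly close to $f^+x$ and $f^-x'$. There is also $\kappa>0$ with
$$n=(n')^\kappa,\qquad m=(m')^\kappa,\qquad\theta(j)=\theta(0)+\kappa j+O(1),$$
where the error is uniform.
\end{lemma}

\begin{proof}
All errors in this proof are uniform. Let $y_1,y_2$ have the same first coordinate $x$, of height $j$. They are joined by a path with heights at least $j$. So $\bar fy_1$ and $\bar fy_2$ are joined by a path with heights at least $\theta(j)-O(1)$, and their first coordinates have a common ancestor at height $\theta(j)-O(1)$. These coordinates have height $\theta(j)+O(1)$, so they are uniformly close. This defines $f^+x$ up to a uniform error.

The map $f^+$ is coarsely Lipschitz, since every edge of $T_n$ is the projection of an edge of $Y$. A quasi-inverse of $\bar f$ gives a quasi-inverse of $f^+$. The construction of $f^-$ is symmetric.

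Let $i\leq j$. A vertex of $T_n$ at height $i$ has $n^{j-i}$ descendants at height $j$. Their images under $f^+$ have height $\theta(j)+O(1)$ and, as above, descend from a single vertex of height $\theta(i)-O(1)$. Since $f^+$ is boundedly finite-to-one, $n^{j-i}\leq C(n')^{\theta(j)-\theta(i)}$ for a uniform $C$. The quasi-inverse gives the opposite inequality, and $T_m$ is treated in the same way. Thus
$$n^{j-i}\asymp(n')^{\theta(j)-\theta(i)},\qquad m^{j-i}\asymp(m')^{\theta(j)-\theta(i)}.$$
At least one of $m,n$ exceeds $1$, so taking logarithms proves the lemma.
\end{proof}

\subsection*{Step 4: the types are equivalent.}

\begin{proposition}\label{prop:onlyif}
The types $(M,m,n)$ and $(N,m',n')$ are equivalent.
\end{proposition}

\begin{proof}
By symmetry, assume $n\geq2$, so that $n'\geq2$. Note that $Y(1,n)=T_n$. By Lemmas \ref{lem:trees} and \ref{lem:product}, the map $(v,x)\mapsto(v,f^+x)$ is a quasi-isometry $X(n,1,n)\to X(n',1,n')$. These spaces are quasi-isometric to $\BS(1,n)$ and $\BS(1,n')$. By Theorem \ref{thm:FM}, $\kappa=s/r$ for some integers $r,s\geq1$. Hence $n^r=(n')^s$ and $m^r=(m')^s$.

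Put $M_1=M^r$ and $N_1=N^s$. Taking $h(y)=-rj$ in \eqref{eq:linear} gives $|M_1^jv|\asymp|N_1^jLv|$, uniformly in $j$ and $v$. For $\rho>0$ and an integer $e\geq0$, consider the subspace
$$V_{\rho,e}(M_1)=\{v:|M_1^jv|=O(\rho^jj^{e-1})\text{ as }j\to+\infty\}.$$
A complex Jordan block of size $d$ with eigenvalue $\lambda$ contributes $d$ to its dimension if $|\lambda|<\rho$. It contributes $\min(d,e)$ if $|\lambda|=\rho$, and $0$ otherwise. So the dimensions of these subspaces determine the absolute Jordan form. Since $L$ maps $V_{\rho,e}(M_1)$ onto $V_{\rho,e}(N_1)$, the absolute Jordan forms of $M_1$ and $N_1$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Propositions \ref{prop:abc} and \ref{prop:action}, each group is quasi-isometric to the model space of its type, and $mn>1$ for $\Gamma$. Now apply Lemma \ref{lem:if} and Proposition \ref{prop:onlyif}.
\end{proof}

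\section{Groups quasi-isometric to $X(M,m,n)$}\label{sec:structure}

Let $\Lambda$ be a finitely generated group quasi-isometric to $X=X(M,m,n)$, where $mn>1$. By symmetry, assume $n\geq2$. We construct a horocyclic structure on a finite index subgroup of $\Lambda$ in four steps.

\subsection*{Step 1: $\Lambda$ virtually acts on two trees.}
Transport left multiplication to $X$. This gives a quasi-action of $\Lambda$ on $X$ by quasi-isometries with common constants, whose orbit maps are quasi-isometries. By Proposition \ref{prop:fibers}, it descends to a cobounded quasi-action on $Y$. Replace $\Lambda$ by the subgroup of index at most $2$ for which $\theta$ is coarsely increasing.

Lemma \ref{lem:trees}, in which now $\kappa=1$, gives cobounded quasi-actions on $T_n$ and $T_m$. Fix a vertex $y_0\in Y$ and set $c(\lambda)=h(\lambda y_0)-h(y_0)$. Then
$$h(\lambda y)=h(y)+c(\lambda)+O(1)$$
uniformly in $\lambda$ and $y$. So $c$ is an unbounded quasimorphism, and $\Lambda$ fixes the downward end of each tree. Let $\bar c$ be the homogenization of $c$, which is at bounded distance from $c$.

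By Theorem \ref{thm:MSW}, the quasi-action on $T_n$ is quasi-conjugate to an action on a locally finite tree $T^+$. This action fixes the end $\omega^+$ corresponding to the downward end of $T_n$. The change in a Busemann function at $\omega^+$ is a homomorphism $\Lambda\to\Z$. Let $\Lambda_0$ be its kernel.

An element of $\Lambda_0$ fixes a ray to $\omega^+$, so it has bounded orbits in $T_n$. If $\lambda\notin\Lambda_0$, then one of $\lambda^{\pm1}$ translates towards $\omega^+$, so $c$ tends to $-\infty$ along its powers. Thus $\Lambda_0=\{\lambda:\bar c(\lambda)=0\}$, and
$$\Lambda=\Lambda_0\rtimes\langle t\rangle$$
for some $t$ with $\bar c(t)>0$. The element $t$ translates away from $\omega^+$.

If $m\geq2$, the same argument gives an action on a locally finite tree $T^-$ fixing an end $\omega^-$. It has the same elliptic subgroup $\Lambda_0$, and $t$ translates towards $\omega^-$. If $m=1$, let $T^-$ be a line on which $\Lambda_0$ acts trivially and $t$ translates by one unit towards an end $\omega^-$. This action is quasi-conjugate to the quasi-action on $T_1$, because $c(t^j\lambda)=j\bar c(t)+O(1)$ for $\lambda\in\Lambda_0$.

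Choose vertices $x^\pm$ on the axes of $t$ in $T^\pm$, and let $B^\pm\subset\Lambda_0$ be their stabilizers. The trees are locally finite, and each element of $\Lambda_0$ fixes a ray to $\omega^\pm$. So (H2) holds with $\Lambda_0$ in place of $G_0$.

\subsection*{Step 2: $P=B^+\cap B^-$ is virtually $\Z^k$.}
By \eqref{eq:DL}, a subset of $\Lambda$ moves $y_0$ a bounded distance if and only if it moves the pair $(x^+,x^-)$ a bounded distance. In particular, the orbit of $P$ through a point of $F_{y_0}$ stays near $F_{y_0}$.

Conversely, the elements moving $(x^+,x^-)$ a distance at most $r$ form a symmetric set. By local finiteness, this set is a finite union of cosets $\lambda P$, hence also a finite union of cosets $P\lambda$. So it lies within a bounded word distance of $P$. Since the quasi-action on $X$ is cobounded, the orbit of $P$ is at finite Hausdorff distance from $F_{y_0}$.

By \eqref{eq:basic}, it follows that $P$, with the metric induced from $\Lambda$, is coarsely equivalent to $\R^k$. It is therefore finitely generated and quasi-isometric to $\R^k$. Any such group is virtually $\Z^k$, by the theorems of Gromov \cite{Gr} and Pansu \cite{Pa}.

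\subsection*{Step 3: $B^+\backslash\Lambda_0/B^-$ is finite.}
Let $\lambda\in\Lambda_0$. Since $c$ is bounded on $\Lambda_0$, there is a vertex $y\in Y$ with the same first coordinate as $y_0$, whose second coordinate is close to that of $\lambda y_0$. By coboundedness, $\mu y_0$ is close to $y$ for some $\mu\in\Lambda$. All these bounds are independent of $\lambda$.

Then $\mu\inv$ moves the pair $(x^+,\lambda x^-)$ into a fixed finite neighborhood of $(x^+,x^-)$. So the pairs $(x^+,\lambda x^-)$ lie in finitely many $\Lambda$-orbits. Two such pairs are in the same orbit exactly when the corresponding elements of $\Lambda_0$ are in the same double coset.

\subsection*{Step 4: the torsion subgroup.}
Choose a finite index subgroup $Q\cong\Z^k$ of $P$. Since $T^\pm$ are locally finite, $\Lambda$ commensurates $Q$. Conjugation therefore defines a homomorphism $\Lambda\to\GL(Q\otimes\Q)$.

The group $\Lambda_0$ is the increasing union of the groups $P_{j,j}=t^{-j}B^+t^j\cap t^jB^-t^{-j}$. Each contains $Q$ with finite index, so it has finite image in $\GL_k(\Q)$. Finite subgroups of $\GL_k(\Q)$ have bounded order, by Minkowski's theorem. So $\Lambda_0$ has finite image. Let $G_0\subset\Lambda_0$ be the kernel. Then $G=G_0\rtimes\langle t\rangle$ has finite index in $\Lambda$.

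Each group $G_0\cap P_{j,j}$ is finitely generated, and each of its generators centralizes a finite index subgroup of $Q$. So its center has finite index, and its commutator subgroup is finite by Schur's theorem. Its torsion elements therefore form a subgroup with abelian quotient. Taking the union over $j$ proves (H1) for $G_0$.

Replace $B^\pm$ by their finite index subgroups $B^\pm\cap G_0$. Conditions (H2) and (H3) still hold, and $B^+\backslash G_0/B^-$ is still finite. For large $j$, the group $t^{-j}B^+t^j$ contains a representative of every double coset. Replacing $B^+$ by this conjugate gives (H4). It preserves (H2), and it enlarges $P$ only by a finite index. So $G$ has a horocyclic structure.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Suppose that $\Lambda$ is quasi-isometric to $\Gamma$. By Steps 1--4, a finite index subgroup $G\subset\Lambda$ has a horocyclic structure. By Proposition \ref{prop:action}, the model space of its type is quasi-isometric to $\Gamma$. So the types are equivalent, by Proposition \ref{prop:onlyif}. The converse follows from Proposition \ref{prop:action} and Lemma \ref{lem:if}.

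Finally, $W$ is locally finite and $G/W=A\rtimes\langle t\rangle$ is finitely generated. Finitely many generators of the module $A$ span a lattice in $A\otimes\Q$. A basis of this lattice identifies $G/W$ with some $\Gamma_N$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

\begin{lemma}\label{lem:finite}
If $G$ has a horocyclic structure with $W$ finite, then $G$ has a finite index subgroup isomorphic to some $\Gamma_N$.
\end{lemma}

\begin{proof}
Let $e=|W|$, and let $C$ be the centralizer of $W$ in $G_0$. It has finite index in $G_0$ and is normalized by $t$. The commutators of $C$ lie in $W\cap C$, which is central in $C$. So $g\mapsto g^{2e}$ is an endomorphism of $C$, with kernel $W\cap C$. Its image $C'$ is torsion-free abelian and is normalized by $t$.

If $\bar C$ is the image of $C$ in $A$, then the image of $C'$ is $2e\bar C$. This has finite index in $\bar C$, since $\bar C$ is torsion-free of finite rank. Hence $C'\rtimes\langle t\rangle$ has finite index in $G$. It is finitely generated, so it is isomorphic to some $\Gamma_N$.
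\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
\emph{Part 1.} Let $\Lambda$ be quasi-isometric to $\Gamma$. By Theorem \ref{thm:structure} and Lemma \ref{lem:balance}, a finite index subgroup of $\Lambda$ has a horocyclic structure of type $(N,wm_N,wn_N)$, and this type is equivalent to $(M,m,n)$. If $w\geq2$ is impossible, then $W$ is finite and Lemma \ref{lem:finite} applies.

Conversely, suppose that such a type exists with $w\geq2$. The group
$$\Big(\sum_{j\in\Z}N^j\Z^k\ \oplus\ \bigoplus_{\Z}\Z/w\Big)\rtimes\Z,$$
where $\Z$ acts by $N$ and by the shift, has type $(N,wm_N,wn_N)$. It is quasi-isometric to $\Gamma$ by Theorem \ref{thm:class}. It contains an infinite torsion subgroup, so it is not virtually torsion-free.

\emph{Part 2.} Equivalence of types preserves coprimality of the last two entries, and $w$ divides both of them.

\emph{Part 3.} Suppose that $(M,m_M,n_M)$ is equivalent to $(N,wm_N,wn_N)$. After possibly inverting $N$, we have $m_M^r=(wm_N)^s$. We can also order the eigenvalues $\lambda_i$ of $M$ and $\mu_i$ of $N$ so that $|\lambda_i|^r=|\mu_i|^s$. Since $\lambda_i$ is real, this means that $\lambda_i^{2r}=(\mu_i\bar\mu_i)^s$.

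Extend each $p$-adic absolute value to the algebraic numbers in $\mathbb C$. Complex conjugation permutes the $\mu_i$, so \eqref{eq:gauss} gives
$$m_M^{2r}=\prod_p\prod_i\max(1,|\mu_i\bar\mu_i|_p)^s\leq\prod_p\prod_i\max(1,|\mu_i|_p)^s\max(1,|\bar\mu_i|_p)^s=m_N^{2s}.$$
Hence $w=1$, and part 1 applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rankone}]
The group $\Gamma(m,n)$ has type $(n/m,m,n)$, so the second assertion is a case of Theorem \ref{thm:class}.

Let $\Lambda$ be quasi-isometric to $\Gamma(m,n)$. By Theorem \ref{thm:rigid}(2), it has a finite index subgroup $\Gamma_N$. By Theorem \ref{thm:class}, $N$ is a rational number with $|N|^s=(n/m)^r$ for some nonzero integers $r,s$. Then $\Z[N^{\pm1}]=\Z[1/mn]$. So $\Z[1/mn]\rtimes_{(n/m)^{2r}}\Z$ has finite index in both $\Gamma_N$ and $\Gamma(m,n)$. The converse holds because commensurable groups are quasi-isometric.
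\end{proof}

\begin{thebibliography}{MSW03}

\bibitem[BS78]{BS} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978).

\bibitem[Cap24]{Cap} N. Caplinger, \emph{Solvable Baumslag-Solitar lattices}, arXiv preprint, August 2024.

\bibitem[CFK12]{CFK} Y. Cornulier, D. Fisher and N. Kashyap, \emph{Cross-wired lamplighter groups}, New York J. Math. 18 (2012). arXiv:1206.0449.

\bibitem[Dym15]{Dy} T. Dymarz, \emph{Envelopes of certain solvable groups}, Comment. Math. Helv. 90 (2015).

\bibitem[EFW13]{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. 177 (2013).

\bibitem[FM98]{FM98} B. Farb and L. Mosher, \emph{A rigidity theorem for the solvable Baumslag-Solitar groups}, with an appendix by D. Cooper, Invent. Math. 131 (1998).

\bibitem[FM99]{FM99} B. Farb and L. Mosher, \emph{Quasi-isometric rigidity for the solvable Baumslag-Solitar groups, II}, Invent. Math. 137 (1999).

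\bibitem[FM00a]{FM00} B. Farb and L. Mosher, \emph{On the asymptotic geometry of abelian-by-cyclic groups}, Acta Math. 184 (2000).

\bibitem[FM00b]{FMp} B. Farb and L. Mosher, \emph{Problems on the geometry of finitely generated solvable groups}, Contemp. Math. 262 (2000).

\bibitem[GT24]{GT} A. Genevois and R. Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. 238 (2024).

\bibitem[Gro81]{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem[LB25]{LB} A. Le Boudec, \emph{Solvable groups with a common cocompact envelope}, preprint, 2025.

\bibitem[MSW03]{MSW} L. Mosher, M. Sageev and K. Whyte, \emph{Quasi-actions on trees I. Bounded valence}, Ann. of Math. 158 (2003).

\bibitem[Ope26]{OAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, September 2026, github.com/openai/math.

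\bibitem[Pan83]{Pa} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[Why01]{Wh01} K. Whyte, \emph{The large scale geometry of the higher Baumslag-Solitar groups}, Geom. Funct. Anal. 11 (2001).

\bibitem[Why10]{Wh10} K. Whyte, \emph{Coarse bundles}, arXiv preprint, 2010.

\end{thebibliography}

\end{document}
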